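\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Water waves with arbitrary contact angles]{Water waves with surface tension in a corner domain: local well-posedness for all contact angles}
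\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional capillary-gravity water-waves problem with moving contact points is locally well-posed for all contact angles in $(0,\pi)$, over an arbitrary smooth bottom. Earlier results required acute angles. The solutions are classical, they are unique among classical solutions, and they depend continuously on the data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An ideal fluid in irrotational motion fills a bounded, simply connected plane domain $\Om_t$. The boundary consists of a free arc $\G_t$ and an arc $\G_b$ of a fixed, smooth, properly embedded curve $S$, the bottom. The arcs meet at two contact points $p_l,p_r$, with interior angles $\om_l,\om_r$. The velocity $v$ and the pressure $P$ satisfy
\[
\mathrm{(WW)}\qquad
\begin{cases}
\pa_tv+v\cdot\na v=-\na P-g\mathbf e_z,\quad \dive v=\curl v=0&\text{in }\Om_t,\\
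P=\sigma\kappa,\quad \G_t\text{ has normal velocity }v\cdot N_t&\text{on }\G_t,\\
v\cdot N_b=0&\text{on }\G_b,\\
\beta_cv_i=\sigma(\cos\om_s-\cos\om_i)&\text{at }p_i\ (i=l,r).
\end{cases}
\]
Here $\kappa$ is the curvature, $N_t,N_b$ are the outward normals, and $v_i$ is the component of $v(p_i)$ along the unit tangent of $S$ that points out of $\G_b$. The constants are the surface tension $\sigma>0$, gravity $g$, the stationary angle $\om_s$ and the friction coefficient $\beta_c\ge0$. The last line is the contact law of Ren and E \cite{RE}. For $\beta_c=0$ it is Young's law.

We call such a domain a \emph{corner domain} if its free arc is embedded, of class $C^2$, meets $S$ only at its ends, and $\om_l,\om_r\in(0,\pi)$. A \emph{classical solution} is a family of corner domains, whose free arcs have a regular parametrization in $C^2([0,T]\times[0,1])$, together with $(v,P)$ satisfying (WW) pointwise. We require $v,P$ to be continuous up to the boundary and $\pa_tv,\na v,\na P$ to be continuous inside.

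\subsection{Some known results}
We first recall the case without contact points. Local well-posedness for large data is due to Wu \cite{Wu} in infinite depth and to Lannes \cite{L} in finite depth. Surface tension is treated, among others, by Beyer and G\"unther \cite{BG}, Schweizer \cite{Sch}, Coutand and Shkoller \cite{CS}, and Shatah and Zeng \cite{SZ}.

Less is known when the surface touches the bottom. Without surface tension, Alazard, Burq and Zuily \cite{ABZ} treated right angles by reflection. A priori estimates were proved by Kinsey and Wu \cite{KW} for angled crests and vertical walls, by de Poyferr\'e \cite{dP} for small angles, and by Ming \cite{M} in weighted spaces.

The study of (WW) was begun by Ming and Wang. After the a priori estimates of \cite{MW1}, they proved local well-posedness for angles below $\pi/16$ in \cite{MW2}, where general angles are posed as an open problem. In \cite{MW3} they reached all angles in $(0,\pi/2)$, for a bottom which is straight near the contact points. This is the closest earlier result. Huang, Li and Wang \cite{HLW} recently treated compressible fluids, again for acute angles. For viscous fluids near equilibrium, Guo and Tice \cite{GT} allow all angles in $(0,\pi)$; see also \cite{GTWYZ}.

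The value $\pi/2$ is a natural barrier for the inviscid methods. In a sector of opening $\om$, the velocity potential generally contains the term $r^{\pi/\om}\cos(\pi\theta/\om)$, whose Hessian is unbounded when $\om>\pi/2$. Estimates based on the material derivative use a Lipschitz bound on $v$, and this bound is then lost.

\subsection{Main results and ideas}
Fix a corner domain $\Om_*$ with free arc $\G_*$. It may be the initial domain. In Section \ref{sec:surfaces} we construct area-preserving coordinates $(x,y)$ in which $\G_*$ is $\{y=0,\ 0\le x\le1\}$ and the bottom is $\{x=0,1\}$. A nearby free arc is a graph $y=\eta(t,x)$, and $\eta_t\,dx=v\cdot N_t\,ds$. The initial data $(\G_0,v_0)$ are thus described by $(\eta_0,\eta_1)=(\eta,\eta_t)|_{t=0}$.

Let $I=(0,1)$ and $\al=1/16$. Let $W$, $V$, $H$ be the subspaces of elements with mean zero in $C^{1,\al}(\bar I)$, $H^1(I)$, $H^{1/2}(I)^*$. For $k\ge1$ put
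\[
\cJ^k=C^{1,\al}(\bar I)\times W^{k-1}\times V\times H,
\]
and let $X^k_T$ be the space of $\eta$ with $(\eta,\pa_t\eta,\dots,\pa_t^{k+1}\eta)\in C([0,T];\cJ^k)$. The equations formally determine $\eta_j=\pa_t^j\eta(0)$ from the data. The data are \emph{admissible of order $k$} if $J=(\eta_0,\dots,\eta_{k+1})$ belongs to $\cJ^k$, and the equations and their first $k-1$ time derivatives hold at $t=0$, the contact law included. See Definition \ref{def:admissible}.

\begin{theorem}\label{thm:main}
Let $\Om_*$ be a corner domain with any contact angles in $(0,\pi)$. There is $r_0>0$ such that, for all $k\ge2$ and $R>0$, the following holds for some $T>0$. Let the data be admissible of order $k$, with $\|\eta_0\|_{\Lip}\le r_0/4$ and $\|J\|_{\cJ^k}\le R$. Then:
\begin{enumerate}
\item System {\rm(WW)} has a classical solution on $[0,T]$ with these data, and $\eta\in X^k_T$.
\item It is the only classical solution with these data.
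\item The map $J\mapsto\eta$ is continuous from this subset of $\cJ^k$ to $X^k_T$.
\end{enumerate}
\end{theorem}

The condition on $\|\eta_0\|_{\Lip}$ is no restriction, since the choice $\Om_*=\Om_0$ gives $\eta_0=0$. Admissibility is necessary for a solution in $X_T^k$. The second theorem shows that admissible data are plentiful at every angle.

\begin{theorem}\label{thm:data}
Let $\Om_*$ be a corner domain with angles $\om_{l*},\om_{r*}$. Let $\bar\eta_1\in V$ satisfy
\[
\beta_c\bar\eta_1(0)=\sigma(\cos\om_s-\cos\om_{l*}),\qquad
\beta_c\bar\eta_1(1)=\sigma(\cos\om_s-\cos\om_{r*}).
\]
For every $k\ge2$, the pair $(0,\bar\eta_1)$ is a limit in $C^{1,\al}\times V$ of data which are admissible of order $k$ and have the same area and the same contact angles as $\Om_*$.
\end{theorem}

In particular, when $\beta_c>0$, every pair of initial angles in $(0,\pi)^2$ occurs, whatever $\om_s$ is.

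\begin{remark}
If a classical solution has a free surface of class $C^{k+1}$ in $(t,x)$, its data are admissible of order $k$, because the equation can be differentiated at $t=0$. Hence the data of \cite{MW2} are admissible of order $2$, and by uniqueness the two solutions agree. For $k=2$ we use the contact law and one time derivative of it at $t=0$. The papers \cite{MW2} and \cite{MW3} use four and three derivatives respectively.
\end{remark}

\begin{remark}
The velocity is H\"older continuous up to the corners. We do not claim that it is Lipschitz, nor that it has the Sobolev regularity obtained in \cite{MW2} for small angles. The degenerate angles $0$ and $\pi$, vorticity, and three-dimensional flows are not treated.
\end{remark}

We now describe the proof. We write (WW) as Lagrange's equation for $\eta$, with friction at the two ends. This point of view goes back to Miles \cite{Mi} and was used for drops in \cite{BG}. We differentiate only in $t$, at fixed $x$, and never along the flow. In the linearized equation, convection then appears as an antisymmetric term, which drops out of the energy identity. No bound on $\na v$ is needed.

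The remaining terms are shape derivatives of the kinetic energy. We bound all of them by one H\"older-type inequality, Lemma \ref{lem:forms}, which uses only $L^q$ bounds for the Neumann problem. These bounds hold for all angles in $(0,\pi)$. The Lipschitz norm of $\eta_t$ is recovered from the capillary operator, which is elliptic on an interval.

Combining time derivatives with elliptic estimates is a classical scheme; see Dafermos and Hrusa \cite{DH} and, for contact points, \cite{GT,MW3}. Graphs along a transversal field are used in \cite{SZ,MW2}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the elliptic and extension estimates. Section \ref{sec:surfaces} introduces the coordinates and the energies. In Section \ref{sec:formulation} we reduce (WW) to an equation for $\eta$, and Section \ref{sec:linear} treats its linearization. Both theorems are proved in Section \ref{sec:lwp}.

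\subsection{Notations}\mbox{}

\noindent - $\|h\|_{\Lip}=\|h\|_\infty+\|h_x\|_\infty$ and $\|h\|_V=\|h_x\|_{L^2}$.

\noindent - The embedding $V\subset H$ is dense and compact. We regard $H^*$ as a dense subspace of $V^*$.

\noindent - For $F\in V^*$, $G(F)$ is the unique function in $L^2(I)$ with $F[\zeta]=\int_IG(F)\zeta_x\,dx$ for all $\zeta\in V$. We put $Y=\{F: G(F)\in C^\al(\bar I)\}$.

\noindent - For $0\le\eps\le1$,
\[
\|u\|_{\al,\eps}=\|u\|_\infty+\operatorname*{ess\,sup}_{x\ne\tilde x}\frac{|u(x)-u(\tilde x)|}{(|x-\tilde x|+\eps)^\al},
\qquad \|h\|_{1,\eps}=\|h\|_\infty+\|h_x\|_{\al,\eps}.
\]
For $\eps=0$ these are the norms of $C^\al$ and $C^{1,\al}$. The usual product and composition estimates hold for $\|\cdot\|_{\al,\eps}$, uniformly in $\eps$.

\noindent - $\dot W^{1,q}(\Om)=W^{1,q}(\Om)/\R$, with norm $\|\na\cdot\|_{L^q}$, and $1/q+1/q'=1$.

\section{Some preliminaries}\label{sec:prelim}

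We begin with two estimates for the Neumann problem.

\begin{lemma}\label{lem:Lq}
Let $\Om$ be a corner domain and $1<q<\infty$. The map sending $\varphi$ to the functional $\psi\mapsto\int_\Om\na\varphi\cdot\na\psi$ is an isomorphism from $\dot W^{1,q}(\Om)$ onto $\dot W^{1,q'}(\Om)^*$. Its inverse is bounded locally uniformly in $q$.
\end{lemma}

\begin{proof}
By duality and interpolation, it suffices to show that the $L^2$-orthogonal projection of vector fields onto gradients is bounded on $L^q(\Om)$ for $q\ge2$.

We use Warschawski's theorem \cite[Theorem 3.9]{Po}. If a conformal map of the disc sends a boundary point $w_0$ to a point where two Dini-smooth boundary arcs meet at interior angle $\om>0$, then the modulus of its derivative is comparable to $|w-w_0|^{\om/\pi-1}$ near $w_0$. Smooth points correspond to $\om=\pi$. Let $\Xi$ map the upper half-plane conformally onto $\Om$, with $\Xi(0)=p_l$ and $\Xi(\infty)=p_r$. Then
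\[
|\Xi'(w)|\simeq|w|^{\om_l/\pi-1}\quad(|w|\le1),\qquad
|\Xi'(w)|\simeq|w|^{-\om_r/\pi-1}\quad(|w|\ge1).
\]

Pull vector fields back by $\Xi$ as one-forms. The $L^2$ product is preserved, and $L^q(\Om)$ becomes $L^q$ with the weight
\[
|\Xi'|^{2-q}\simeq\max\big(|w|^{(q-2)(1-\om_l/\pi)},\,|w|^{(q-2)(1+\om_r/\pi)}\big).
\]
Both exponents lie in $[0,2(q-1))$, so the right side is a Muckenhoupt weight of class $A_q(\R^2)$. After reflection across the real axis, the projection is given by products of two Riesz transforms. These are bounded on $L^q$ with any $A_q$ weight \cite{CF}.
\end{proof}

\begin{lemma}\label{lem:holder}
Let $\Om$ be bounded by two $C^{1,\al}$ arcs $\G,\G_b$ meeting at angles in $(0,\pi)$. Let $\phi\in H^1(\Om)$ be harmonic, with normal derivative $f\in C^\al(\G)$ on $\G$ and $0$ on $\G_b$. Then $\na\phi\in C^\gamma(\bar\Om)$ for some $\gamma>0$. The exponent and the bound are uniform if the domains are uniformly Lipschitz, the arcs are bounded in $C^{1,\al}$, the angles stay in a compact subset of $(0,\pi)$, and $f$ is bounded in $C^\al$.
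\end{lemma}

\begin{proof}
The harmonic conjugate $\Psi$ of $\phi$ has continuous boundary values, of class $C^{1,\al}$ on each arc. It is bounded by the maximum principle. Away from the corners the claim is the $C^{1,\al}$ boundary estimate for the Dirichlet problem \cite[Section 8.11]{GiT}.

At a corner $p$ the two tangents are linearly independent. Subtracting an affine function from $\Psi$, we get a harmonic $u$ whose boundary values vanish at $p$ together with both tangential derivatives. Thus $|u|\le Cr^{1+\al}$ on $\pa\Om$, where $r$ is the distance to $p$.

Near $p$ the domain lies in a sector $|\theta|\le\om'/2$ with $\om'<\pi$. Choose $\gamma\in(0,\al]$ with $(1+\gamma)\om'<\pi$. The harmonic function $r^{1+\gamma}\cos((1+\gamma)\theta)$ is at least $cr^{1+\gamma}$ in the sector, so $|u|\le Cr^{1+\gamma}$ by comparison. Now apply the boundary estimate on rescaled dyadic annuli around $p$. On each annulus it gives $|\na u|\le Cr^\gamma$ and a uniform bound for the $C^\gamma$ seminorm of $\na u$. This proves the lemma.
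\end{proof}

Next we define an extension from $I$ to $Q=I\times(-\delta,0)$, where $\delta>0$ is fixed in Section \ref{sec:surfaces}. Extend $h$ evenly and $2$-periodically to $\R$, and set
\[
Eh(x,y)=\chi(y)\int\rho(s)h(x+sy)\,ds,\qquad |h|_p=\|Eh\|_{W^{1,p}(Q)}.
\]
Here $\rho\in C_c^\infty(\R)$ is nonnegative with integral $1$. The cutoff $0\le\chi\le1$ equals $1$ near $0$ and vanishes for $y\le-\delta/2$.

\begin{lemma}\label{lem:ext}
We have $|h|_\infty\le C\|h\|_{\Lip}$ and
\begin{equation}\label{eq:ext}
|h|_{7/2}\le C\|h\|_{H^1}^{1-\al}\|h\|_{L^2}^{\al},\qquad
|h|_{7/4}\le C\|h\|_{W^{1,1}}^{1-\al}\|h\|_{L^1}^{\al}.
\end{equation}
Moreover, for $F\in V^*$,
\begin{equation}\label{eq:crit}
|F[\zeta]|\le M\big(|\zeta|_{7/4}+\|\zeta\|_{L^{14}}\big)\ \text{ for all }\zeta\in V
\quad\Longrightarrow\quad\|G(F)\|_{C^\al}\le CM.
\end{equation}
\end{lemma}

\begin{proof}
The first derivatives of the integral defining $Eh$ are averages of $h_x$ at scale $|y|$, with kernels $\rho(s)$ and $s\rho(s)$. This gives the first bound. After an integration by parts they are also $|y|^{-1}$ times averages of $h$. By Young's inequality, for $r\ge p$,
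\[
\|Eh(\cdot,y)\|_{L^r}+\|\na Eh(\cdot,y)\|_{L^r}\le C|y|^{\frac1r-\frac1p-\al}\|h\|_{W^{1,p}}^{1-\al}\|h\|_{L^p}^\al .
\]
The $r$-th power is integrable in $y$ when $r(1/p+\al)<2$. This holds for $(r,p)=(7/2,2)$ and $(7/4,1)$.

The hypothesis in \eqref{eq:crit} gives $|F[\zeta]|\le CM\|\zeta_x\|_{L^1}$, so $\|G(F)\|_\infty\le CM$. Let $x,\tilde x$ be Lebesgue points of $G(F)$, and $d=|x-\tilde x|$. Take for $\zeta_x$ the difference of the normalized indicator functions of short intervals around $x$ and $\tilde x$. Then $\|\zeta\|_{W^{1,1}}\le C$, $\|\zeta\|_{L^1}\le Cd$ and $\|\zeta\|_{L^{14}}\le Cd^{1/14}$. Shrinking the intervals gives $|G(F)(x)-G(F)(\tilde x)|\le CMd^\al$.
\end{proof}

Note that \eqref{eq:crit} applies to $F\in H^*$ and to $F[\zeta]=\int u\zeta$ with $u\in L^2$. The functionals $\zeta\mapsto\zeta(0),\zeta(1)$ also lie in $Y$, since for them $G$ is affine.

\section{Definitions of surfaces and domains}\label{sec:surfaces}

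\subsection{Coordinates}
Let $d$ be the signed distance to $S$, positive on the side of the fluid near the contact points. Orient $\G_*$ from $p_l$ to $p_r$, with $\Om_*$ on its right. Since $\sin\om_{i*}>0$, the function $d$ has positive derivative along $\G_*$ at $p_l$, and so has $1-d$ at $p_r$.

Hence there is a smooth function $\Theta$ near $\G_*$ which equals $d$ near $p_l$, equals $1-d$ near $p_r$, and has positive derivative along $\G_*$. To obtain it, choose such a function on $\G_*$, extend it by a partition of unity, and mollify away from the ends.

The field $\mu=(-\pa_2\Theta,\pa_1\Theta)$ is transversal to $\G_*$ and points out of $\Om_*$. Near $p_i$ it is the unit tangent of $S$ pointing out of $\G_b$. Let $X(x,0)$ be the point of $\G_*$ where $\Theta=x$, and let $y\mapsto X(x,y)$ be the integral curve of $\mu$ through it. Then $\Theta(X(x,y))=x$, and so
\[
X_y=\mu,\qquad\det(X_x,X_y)=X_x\cdot\na\Theta=1 .
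\]
For small $\delta$, the map $X$ is a $C^2$ embedding of $\bar I\times[-\delta,\delta]$, and all its $y$-derivatives are $C^2$. The sides $x=0,1$ parametrize arcs of $S$ by arc length. The part of $\Om_*$ in the image of $I\times(-\delta,\delta)$ is $X(Q)$.

Let $\cO=\{\eta:\|\eta\|_{\Lip}<r_0\}$, with $r_0$ small. For $\eta\in\cO$, let $\G^\eta$ be the arc $x\mapsto X(x,\eta(x))$ and $\Om^\eta$ the corresponding domain. Its area is $|\Om_*|+\int_I\eta$. The map
\[
\Phi_\eta\big(X(x,y)\big)=X\big(x,y+E\eta(x,y)\big),
\]
extended by the identity outside $X(Q)$, is a uniformly bi-Lipschitz map from $\Om_*$ onto $\Om^\eta$. For $\eta\in\cO\cap C^1$ the contact angles stay in a compact subset of $(0,\pi)$.

\subsection{The kinetic and potential energies}
Put $A(\eta)=(\det D\Phi_\eta)\,D\Phi_\eta^{-1}D\Phi_\eta^{-T}$ and
\[
\langle\cL(\eta)\varphi,\psi\rangle=\int_{\Om_*}A(\eta)\na\varphi\cdot\na\psi .
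\]
At each point $A(\eta)$ is a smooth function of $(E\eta,\na E\eta)$, with uniformly bounded derivatives, and $A(0)$ is the identity. By Lemma \ref{lem:Lq} and a Neumann series, we can fix $r_0$ so that $\cL(\eta):\dot W^{1,q}\to(\dot W^{1,q'})^*$ has a uniformly bounded inverse for all $\eta\in\cO$ and $14/13\le q\le14$.

We identify $f\in H$ with the functional $\psi\mapsto\langle f,\psi\circ X(\cdot,0)\rangle$, and write
\[
[f]_2=\|f\|_H,\qquad[f]_{14}=\|f\|_{L^{14}}.
\]
By the trace theorem, this functional has norm at most $C[f]_q$ in $(\dot W^{1,q'})^*$, for $q=2,14$. For $q=2$ the two norms are equivalent, because the trace onto $H^{1/2}(I)$ is surjective.

The function $\phi=(\cL(\eta)^{-1}f)\circ\Phi_\eta^{-1}$ is the potential of the flow in $\Om^\eta$ with flux $f\,dx$ through $\G^\eta$ and no flux through the bottom. Its kinetic energy is $\frac12m(\eta)[f,f]$, where
\[
m(\eta)[f,\tilde f]=\langle\tilde f,\cL(\eta)^{-1}f\rangle .
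\]
This form is symmetric, bounded and coercive on $H$, uniformly in $\cO$. We write $m^{(n)}[h_1,\dots,h_n;f,\tilde f]$, or $m'$, $m''$, for its derivatives in $\eta$. We call the $h_i$ \emph{shape arguments} and $f,\tilde f$ \emph{flux arguments}.

\begin{lemma}\label{lem:forms}
Let $q_1,q_2\in\{2,14\}$ and $\sum_i1/p_i+1/q_1+1/q_2\le1$. Then, for $\eta\in\cO$,
\[
\big|m^{(n)}(\eta)[h_1,\dots,h_n;f,\tilde f]\big|\le C_n\,[f]_{q_1}[\tilde f]_{q_2}\prod_i|h_i|_{p_i}.
\]
As a multilinear form for these norms, $m^{(n)}(\eta)$ is a smooth function of $\eta\in\cO\subset\Lip$, and each of its derivatives is bounded on $\cO$.
\end{lemma}

\begin{proof}
The $n$-th derivative of $\cL^{-1}$ is a finite sum of products
\[
\pm\,\cL^{-1}\,D^{n_1}\cL\;\cL^{-1}\cdots D^{n_s}\cL\;\cL^{-1},
\]
among whose factors the $h_i$ are distributed. The coefficient of $D^{j}\cL[h_1,\dots,h_j]$ is bounded pointwise by $C\prod_i(|Eh_i|+|\na Eh_i|)$. So the same formula defines $m^{(n)}$ when the $h_i$ are not Lipschitz.

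Start from $\na\cL^{-1}f\in L^{q_1}$. By H\"older's inequality, each factor $D^j\cL$ raises the reciprocal exponent by the sum of the corresponding $1/p_i$. Each factor $\cL^{-1}$ preserves the exponent, since all exponents met lie in $[q_2',q_1]\subset[14/13,14]$. Pairing with $\tilde f$ gives the estimate. A further derivative in $\eta$ adds a shape argument with $p=\infty$, which gives the last assertion.
\end{proof}

It is convenient to call the reciprocal exponent of an argument its \emph{cost}. By Lemma \ref{lem:ext} the costs are as follows, and a term is bounded when its total cost is at most $1$.
\[
\begin{array}{c|ccc|cc}
&\multicolumn{3}{c|}{\text{shape argument}}&\multicolumn{2}{c}{\text{flux argument}}\\
\text{norm}&\Lip&|\cdot|_{7/2}\text{ or }V&|\cdot|_{7/4}&L^{14}\text{ or }V&H\\ \hline
\text{cost}&0&2/7&4/7&1/14&1/2
\end{array}
\]

The capillary, gravitational and wetting energies add up, modulo a constant, to
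\begin{gather*}
U(\eta)=\int_I\ell(x,\eta,\eta_x)\,dx-\sigma\cos\om_s\,\big(\eta(0)+\eta(1)\big),\\
\ell(x,y,p)=\sigma|X_x+pX_y|+g\int_0^yX(x,\tilde y)\cdot\mathbf e_z\,d\tilde y .
\end{gather*}
The function $\ell$ is smooth in $(y,p)$, and it is $C^1$ in $x$ together with all its $(y,p)$-derivatives. On $\cO$ we have $\ell_{pp}=\sigma|X_x+pX_y|^{-3}\ge\nu>0$. The derivatives $U^{(n)}(\eta)$ are bounded when two arguments are in $H^1$ and the others are Lipschitz. For $\eta\in C^2$ the first variation of length gives
\begin{equation}\label{eq:U}
U'(\eta)[\zeta]=\int_I(\sigma\kappa+gz)\zeta\,dx+\sigma\sum_{i=l,r}(\cos\om_i-\cos\om_s)\,\zeta|_{p_i},
\end{equation}
where $\zeta|_{p_l}=\zeta(0)$ and $\zeta|_{p_r}=\zeta(1)$. Finally, the friction form is
\[
b[h,\zeta]=\beta_c\big(h(0)\zeta(0)+h(1)\zeta(1)\big).
\]

\section{Equivalent formulation of the problem}\label{sec:formulation}

\subsection{The equation of the free surface}
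Let $\cC_T$ be the set of curves in $C^1([0,T];C^1(\bar I))\cap C^2([0,T];C^0(\bar I))$ which take values in $\cO$ and have constant mean. For $\eta\in\cC_T$ and $\zeta\in V$ define
\begin{equation}\label{eq:lagrange}
\cE(\eta)[\zeta]=\frac d{dt}\,m(\eta)[\eta_t,\zeta]-\frac12m'(\eta)[\zeta;\eta_t,\eta_t]+U'(\eta)[\zeta]+b[\eta_t,\zeta].
\end{equation}

\begin{proposition}\label{prop:equiv}
If $\eta\in\cC_T$ is bounded in $C^{1,\al}$ and $\cE(\eta)=0$, then $\G^{\eta(t)}$ is the free surface of a classical solution. Conversely, if a classical solution has free surface $\G^{\eta(t)}$ with $\eta\in C^2([0,T]\times\bar I)$ taking values in $\cO$, then $\eta\in\cC_T$, $\cE(\eta)=0$, and $(v,P)$ is determined by $\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the shape derivative.} Let $\eta\in\cO\cap C^{1,\al}$ and let $f\in C^\al$ have mean zero. Let $\varphi=\cL(\eta)^{-1}f$ and $v=\na(\varphi\circ\Phi_\eta^{-1})$. By Lemma \ref{lem:holder}, $v$ is continuous on $\overline{\Om^\eta}$.

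For Lipschitz $\zeta$, the field $\xi=(\pa_s\Phi_{\eta+s\zeta}|_{s=0})\circ\Phi_\eta^{-1}$ is Lipschitz, is tangent to the bottom, and equals $\zeta\mu$ on $\G^\eta$. Since $\dive v=\curl v=0$,
\begin{align*}
-m'[\zeta;f,f]&=\int_{\Om_*}DA[\zeta]\na\varphi\cdot\na\varphi
=\int_{\Om^\eta}\Big(|v|^2\dive\xi-2v\cdot(v\cdot\na)\xi\Big)\\
&=\int_{\Om^\eta}\dive\big(|v|^2\xi-2(v\cdot\xi)v\big).
\end{align*}
On $\G^\eta$ we have $\xi\cdot N\,ds=\zeta\,dx$ and $v\cdot N\,ds=f\,dx$. Both normal components vanish on the bottom. Hence
\begin{equation}\label{eq:hadamard}
-\frac12m'[\zeta;f,f]=\int_I\Big(\frac12|v|^2-f\,v\cdot\mu\Big)\zeta\,dx .
\end{equation}

\emph{Step 2: Bernoulli's law.} Let $\eta\in\cC_T$ be bounded in $C^{1,\al}$. Take $f=\eta_t$, normalize $\varphi$ to have mean zero, and put $\Phi=\Phi_{\eta(t)}$ and $\phi=\varphi\circ\Phi^{-1}$. Then $\varphi\in C^1([0,T];W^{1,14}(\Om_*))$, so $\varphi_t$ is continuous on $[0,T]\times\overline{\Om_*}$.

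The field $v\circ\Phi$ is continuous in time with values in $L^{14}$, and it is bounded in $C^\gamma$ by Lemma \ref{lem:holder}. So it is continuous on $[0,T]\times\overline{\Om_*}$, and so is $\phi_t\circ\Phi=\varphi_t-\Phi_t\cdot(v\circ\Phi)$. Since $\phi$ and $\phi_t$ are harmonic, $v$ is $C^1$ inside.

We have $m[\eta_t,\zeta]=\int_I\varphi\zeta\,dx$, and $\Phi_t=\eta_t\mu$ on the surface. Together with \eqref{eq:hadamard} this gives
\begin{equation}\label{eq:bern}
\cE(\eta)[\zeta]=\int_IB\zeta\,dx+U'(\eta)[\zeta]+b[\eta_t,\zeta],\qquad B=\phi_t+\tfrac12|v|^2 .
\end{equation}
At a contact point, $v$ is tangent to $S$ and $v\cdot N_t=\eta_t\,\mu\cdot N_t$. Therefore $v_i=\eta_t|_{p_i}$.

\emph{Step 3: conclusion.} Suppose that $\cE(\eta)=0$. Test functions of compact support give
\[
\pa_x\big(\ell_p(x,\eta,\eta_x)\big)=\ell_y+B-c(t),
\]
with $c$ continuous. Since $\ell_{pp}>0$, it follows that $\eta_{xx}$ is continuous in $(t,x)$. Thus $\eta\in C^2([0,T]\times\bar I)$. By \eqref{eq:U} and \eqref{eq:bern}, $B+\sigma\kappa+gz=c(t)$ on the surface, and the contact law holds. So $v$ and $P=c(t)-B-gz$ solve (WW).

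Conversely, a classical solution conserves area, so $\eta\in\cC_T$. Its velocity is the field $v$ of Step 2, by uniqueness for the Neumann problem. Euler's equation says that $P+B+gz$ depends only on $t$, and $P=\sigma\kappa$ on the surface fixes this function. Now \eqref{eq:U} and \eqref{eq:bern} give $\cE(\eta)=0$.
\end{proof}

\subsection{Time derivatives and admissible data}
For a smooth curve, write $\pa_t^j\cE(\eta)=E_j(\eta_0,\dots,\eta_{j+2})$, where $\eta_a=\pa_t^a\eta$. For example,
\[
E_0[\zeta]=m[\eta_2,\zeta]+m'[\eta_1;\eta_1,\zeta]-\tfrac12m'[\zeta;\eta_1,\eta_1]+U'[\zeta]+b[\eta_1,\zeta],
\]
all forms being taken at $\eta_0$. By Leibniz's rule, $E_j[\zeta]$ is the sum of $b[\eta_{j+1},\zeta]$ and a fixed linear combination of the terms
\begin{align*}
&\text{(I)}&&m^{(n)}[\eta_{a_1},\dots,\eta_{a_n};\eta_s,\zeta],&&\textstyle\sum a_i+s=j+2,\\
&\text{(II)}&&m^{(n+1)}[\zeta,\eta_{a_1},\dots,\eta_{a_n};\eta_s,\eta_{s'}],&&\textstyle\sum a_i+s+s'=j+2,\\
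&\text{(III)}&&U^{(n+1)}[\eta_{a_1},\dots,\eta_{a_n},\zeta],&&\textstyle\sum a_i=j,
\end{align*}
in which all indices $a_i,s,s'$ are at least $1$. From now on the $\eta_a$ may be independent variables, with mean zero for $a\ge1$.

\begin{definition}\label{def:admissible}
For $k\ge1$, let $\cA_k$ be the set of $J=(\eta_0,\dots,\eta_{k+1})\in\cJ^k$ such that $\eta_0\in\cO$ and $E_0=\dots=E_{k-1}=0$ in $V^*$. The data $(\eta_0,\eta_1)$ are \emph{admissible of order $k$} if they are the first two entries of some $J\in\cA_k$.
\end{definition}

The next lemma shows that these expressions are defined on $\cJ^k$. The entry $\eta_{j+2}$ occurs in $E_j$ only through $m[\eta_{j+2},\zeta]$. Since $m$ is coercive, $J$ is determined by the data.

\subsection{Estimates for the remainder terms}
Below, $\ell$ and its derivatives are evaluated at $(x,\eta_0,\pa_x\eta_0)$, with $\eta_0\in\cO$.

\begin{lemma}\label{lem:lower}
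We have
\[
G(E_0)=\ell_p+G_0,\qquad G(E_j)=\ell_{pp}\,\pa_x\eta_j+G_j\quad(j\ge1),
\]
where:
\begin{enumerate}
\item $G_0$ is a smooth map from $\cO\times V\times H$ to $C^\al$;
\item for $j\ge1$, $G_j$ is a smooth map with values in the space with norm $\|\cdot\|_{\al,\eps}$, when $\eta_0,\dots,\eta_{j-1}$ are measured in $\|\cdot\|_{1,\eps}$ and $(\eta_j,\eta_{j+1},\eta_{j+2})\in V\times V\times H$.
\end{enumerate}
These maps are bounded and Lipschitz on bounded sets, uniformly in $\eps\in[0,1]$.
\end{lemma}

\begin{proof}
We apply \eqref{eq:crit} to the terms (I) and (II). Thus $\zeta$ costs $1/14$ as a flux argument and $4/7$ as a shape argument.

In (I), either $s=j+2$ and the cost is $1/2+1/14$, or $s\le j+1$. In the second case $\sum a_i\le j+1$, so at most two of the $a_i$ are $\ge j$. The other shape arguments are Lipschitz, and the cost is at most $4/7+1/7$.

In (II) we have $s,s'\le j+1$ and $\sum a_i\le j$, so at most one $a_i$ is $\ge j$. The cost is at most $4/7+2/7+1/7=1$.

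The friction and wetting terms lie in $Y$. For $j=0$, the rest of $U'$ is $\int\ell_p\zeta_x+\int\ell_y\zeta$. For $j\ge1$, the term of type (III) which contains $\eta_j$ is
\[
U''[\eta_j,\zeta]=\int_I(\ell_{pp}\pa_x\eta_j+\ell_{py}\eta_j)\zeta_x+\int_I(\ell_{py}\pa_x\eta_j+\ell_{yy}\eta_j)\zeta .
\]
Here $\eta_j\in C^{1/2}$, and the last integral is covered by \eqref{eq:crit}. The other terms (III) have all $a_i<j$, and the product and composition estimates apply to them. Smoothness follows from multilinearity and Lemma \ref{lem:forms}.
\end{proof}

The linearization of \eqref{eq:lagrange} at $\eta\in\cC_T$ is
\begin{equation}\label{eq:L}
L_\eta h[\zeta]=\frac d{dt}\Big(m[h_t,\zeta]+c[h,\zeta]+b[h,\zeta]\Big)-c[\zeta,h_t]+a[h,\zeta],
\end{equation}
where
\[
c[h,f]=m'[h;\eta_t,f],\qquad a[h,\zeta]=U''[h,\zeta]-\tfrac12m''[h,\zeta;\eta_t,\eta_t].
\]

\begin{lemma}\label{lem:top}
Let $k\ge2$. For a smooth curve $\eta$,
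\[
\pa_t^k\cE(\eta)=L_\eta(\pa_t^k\eta)-f_1-f_2 .
\]
Here $f_1\in H^*$, $f_2\in V^*$ and $\pa_tf_2\in V^*$ are functions of
\[
(\eta_0,\dots,\eta_{k+1})\in\cO\times\Lip^{k-1}\times V\times H
\]
which are bounded and Lipschitz on bounded sets.
\end{lemma}

\begin{proof}
Subtracting $L_\eta\eta_k$ from $E_k$ removes the friction term and the terms
\begin{gather*}
m[\eta_{k+2},\zeta],\qquad m'[\eta_{k+1};\eta_1,\zeta],\qquad -m'[\zeta;\eta_1,\eta_{k+1}],\\
-\tfrac12m''[\zeta,\eta_k;\eta_1,\eta_1],\qquad U''[\eta_k,\zeta].
\end{gather*}
Let $-f_1$ be the sum of the remaining terms (I), and $-f_2$ that of the remaining terms (II) and (III).

In $f_1$ we have $a_i\le k$ and $s\le k+1$, and $\zeta\in H$ costs $1/2$. If $s=k+1$, the term is a multiple of $m'[\eta_1;\eta_{k+1},\zeta]$, of cost $0+1/2+1/2$. Otherwise at most one $a_i$ equals $k$, because $2k+1>k+2$. The cost is then at most $2/7+1/14+1/2$.

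In $f_2$ we have $a_i\le k-1$ and $s,s'\le k$, and $\zeta\in V$ costs $2/7$. A time derivative either adds the Lipschitz argument $\eta_1$ or raises one index. In (II), raising a shape index gives a cost of at most $2/7+2/7+1/7$. Raising a flux index gives at most $2/7+1/2+1/14$. In (III), at most one argument besides $\zeta$ fails to be Lipschitz, and it lies in $V$.
\end{proof}

By the product rule, the formula for $\pa_tf_2$ also holds for $\eta\in X^k_T$.

\begin{remark}\label{rem:weak}
In $E_0,\dots,E_{k-1}$, $f_1$ and $f_2$, the entry $\eta_k$ is measured only in $|\cdot|_{7/2}$ and $L^\infty$. By \eqref{eq:ext}, weak convergence in $V$ implies convergence in these norms. The entry $\eta_{k+1}$ occurs linearly, and it does not occur in $f_2$. So, for fixed $\zeta$, these expressions converge when $\eta_0,\dots,\eta_{k-1}$ converge in $\Lip$ and $(\eta_k,\eta_{k+1})$ converges weakly in $V\times H$. Moreover $f_2$ converges in the norm of $V^*$.
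\end{remark}

\section{The linear problem on the free surface}\label{sec:linear}

Let $L$ be an operator of the form \eqref{eq:L}. We assume that $m,c,a$ are $C^1$ functions of $t\in[0,T]$ with values in the bounded bilinear forms on $H\times H$, $V\times H$ and $V\times V$, and that $m,a$ are symmetric. We assume that their norms are at most $K_0$, that the norms of their time derivatives are at most $K_1$, where $K_1\ge1$, and that
\begin{equation}\label{eq:coercive}
m[f,f]\ge K_0^{-1}\|f\|_H^2,\qquad a[h,h]\ge K_0^{-1}\|h\|_V^2-K_0\|h\|_H^2 .
\end{equation}

These assumptions hold for $L_\eta$ whenever $\eta\in C^1([0,T];\Lip)\cap C^2([0,T];L^\infty)$ has values in $\cO$ and constant mean. Indeed, the bounds follow from Lemma \ref{lem:forms}. The inequality for $a$ follows from $\ell_{pp}\ge\nu$, from $|m''[h,h;\eta_t,\eta_t]|\le C\|\eta_t\|_\infty^2|h|_{7/2}^2$, and from \eqref{eq:ext}. The constant $K_0$ depends only on $\sup_t\|\eta_t\|_\infty$, and $K_1$ only on $\sup_t(\|\eta_t\|_{\Lip}+\|\eta_{tt}\|_\infty)$.

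A source is a sum $f=f_1+f_2$ with given $f_1\in L^1(0,T;H^*)$ and $f_2\in W^{1,1}(0,T;V^*)$. We put
\begin{gather*}
\|f\|_t=\|f_2(0)\|_{V^*}+\int_0^t\big(\|f_1\|_{H^*}+\|\pa_tf_2\|_{V^*}\big),\\
N_h(t)=\|h(t)\|_V+\|h_t(t)\|_H .
\end{gather*}

\begin{lemma}\label{lem:energy}
Let $h\in C^1([0,T];V)\cap C^2([0,T];H)$ satisfy $Lh[h_t]=f[h_t]$. Then
\begin{equation}\label{eq:energy}
N_h(t)\le C_0e^{C_0K_1t}\big(N_h(0)+\|f\|_t\big),
\end{equation}
where $C_0$ depends only on $K_0$.
\end{lemma}

\begin{proof}
Let
\[
e=\tfrac12m[h_t,h_t]+\tfrac12a[h,h]+\tfrac12K_0\|h\|_H^2-f_2[h].
\]
In $Lh[h_t]$ the terms $c[h_t,h_t]$ and $-c[h_t,h_t]$ cancel. Therefore
\begin{equation}\label{eq:identity}
\begin{split}
\frac{de}{dt}+b[h_t,h_t]={}&-\tfrac12(\pa_tm)[h_t,h_t]-(\pa_tc)[h,h_t]+\tfrac12(\pa_ta)[h,h]\\
&+K_0(h,h_t)_H+f_1[h_t]-(\pa_tf_2)[h].
\end{split}
\end{equation}
We have $b[h_t,h_t]\ge0$ and $\|f_2(t)\|_{V^*}\le\|f\|_t$. By \eqref{eq:coercive},
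\[
\sup_{[0,t]}N_h^2\le C\Big(N_h(0)^2+\|f\|_t\sup_{[0,t]}N_h+K_1\int_0^tN_h^2\Big).
\]
Young's and Gronwall's inequalities give \eqref{eq:energy}.
\end{proof}

To extend this to weak solutions we use the method of Friedrichs \cite{F}. Let $\varrho\in C_c^\infty(0,1)$ have integral $1$, and put $S_\tau u(t)=\int\varrho(s)u(t+\tau s)\,ds$.

\begin{proposition}\label{prop:weak}
Let $h\in L^\infty(0,T;V)$, with $h_t\in L^\infty(0,T;H)$, solve $Lh=f$ in the sense of distributions in time. Assume that $(h,h_t)(t)$ converges in $V\times H$ as $t\downarrow0$. Let $T'<T$. Then, as $\tau\downarrow0$,
\[
S_\tau h\to h\ \text{ in }C([0,T'];V)\cap C^1([0,T'];H),\qquad\|LS_\tau h-f\|_{T'}\to0 .
\]
In particular $h$ belongs to this space and satisfies \eqref{eq:energy} on $[0,T']$.
\end{proposition}

\begin{proof}
Let $B(t)$ be a $C^1$ family of bounded operators between Hilbert spaces, and let $u\in L^1$. The commutator
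\[
[S_\tau,B]u(t)=\int\varrho(s)\big(B(t+\tau s)-B(t)\big)u(t+\tau s)\,ds
\]
tends to $0$ in $W^{1,1}(0,T')$. This is clear for $u\in C^1$. An integration by parts in $s$ bounds its $W^{1,1}$ norm by $C\|u\|_{L^1}$, so the general case follows by density.

Regard $m$ and $c$ as operators with values in $H^*$. Regard $a$ and $c^T:u\mapsto c[\cdot,u]$ as operators with values in $V^*$. Since $b$ does not depend on time,
\begin{align*}
LS_\tau h={}&\Big(S_\tau f_1-\pa_t[S_\tau,m]h_t-\pa_t[S_\tau,c]h\Big)\\
&+\Big(S_\tau f_2+[S_\tau,c^T]h_t-[S_\tau,a]h\Big).
\end{align*}
The first bracket tends to $f_1$ in $L^1(H^*)$, and the second to $f_2$ in $W^{1,1}(V^*)$. The initial values of $(S_\tau h,\pa_tS_\tau h)$ converge by assumption. Lemma \ref{lem:energy}, applied to $S_\tau h-S_{\tau'}h$, shows that $S_\tau h$ is a Cauchy family. Its limit is $h$, and \eqref{eq:energy} passes to the limit.
\end{proof}

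\section{Local well-posedness}\label{sec:lwp}

Fix $k\ge2$ and $J\in\cA_k$ with $\|\eta_0\|_{\Lip}\le r_0/4$ and $\|J\|_{\cJ^k}\le R$. Constants may depend on $k$, on the coordinates and on the physical parameters.

\subsection{The approximation scheme}
Let $N$ be a power of $2$ and $\eps=1/N$. Divide $I$ into $N$ equal cells. Let $V_N\subset V$ consist of the functions which are affine on each cell, and let $\bar u$ denote the function obtained by averaging $u$ over each cell. A functional $F$ vanishes on $V_N$ if and only if $\overline{G(F)}=0$. Also $\|\bar u\|_{\al,\eps}\le C\|u\|_{\al,\eps}$.

For $j\le k$, let $\eta_j^N$ be the piecewise affine interpolant of $\eta_j$, with its mean subtracted when $j\ge1$. Let $\eta_{k+1}^N$ be the $H$-orthogonal projection of $\eta_{k+1}$ on $V_N$. Then $J^N=(\eta_j^N)_j$ tends to $J$ in $\Lip^k\times V\times H$, and
\[
\|\eta_0^N\|_{\Lip}\le r_0/4,\qquad\sum_{j<k}\|\eta_j^N\|_{1,\eps}+\|\eta_k^N\|_V+\|\eta_{k+1}^N\|_H\le CR .
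\]
The element $J^N$ need not be admissible. We correct for this with the source
\[
r^N(t)=\sum_{j=0}^{k-1}\frac{t^j}{j!}E_j(J^N).
\]
Its coefficients tend to $0$ in $V^*$, and $\|G(E_j(J^N))\|_{\al,\eps}\le C(R)$ by Lemma \ref{lem:lower}.

Let $\eta^N(t)\in\eta_0^N+V_N$ solve
\begin{equation}\label{eq:galerkin}
\cE(\eta^N)[\zeta]=r^N[\zeta]\quad(\zeta\in V_N),\qquad(\eta^N,\pa_t\eta^N)(0)=(\eta_0^N,\eta_1^N).
\end{equation}
Since $m$ is positive definite, this is a smooth system of ordinary differential equations. Differentiating it at $t=0$ shows by induction that $\pa_t^j\eta^N(0)=\eta_j^N$ for all $j\le k+1$. Put
\[
M(t)=\sum_{j=1}^k\|\pa_t^j\eta^N\|_V+\|\pa_t^{k+1}\eta^N\|_H .
\]

\begin{proposition}\label{prop:uniform}
There are $T>0$ and $C$, depending on $R$ but not on $N$, such that $\eta^N$ exists on $[0,3T]$ and satisfies
\[
\|\eta^N\|_{\Lip}\le r_0/2,\qquad M(t)+\sum_{j<k}\|\pa_t^j\eta^N\|_{1,\eps}\le C .
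\]
\end{proposition}

\begin{proof}
Write $\eta=\eta^N$. Let $M_*\ge\max(1,2M(0))$, to be chosen in terms of $R$. Consider an interval of times $t\le1/M_*$ on which
\begin{equation}\label{eq:boot}
M(t)\le M_*,\qquad\|\eta(t)-\eta_0^N\|_{1,\eps}\le r_0/4 .
\end{equation}

\emph{Step 1: lower derivatives.} Differentiate \eqref{eq:galerkin} $j$ times, where $1\le j\le k-1$. The function $\pa_x\pa_t^j\eta$ is constant on each cell. So Lemma \ref{lem:lower} gives
\[
\overline{\ell_{pp}}\;\pa_x\pa_t^j\eta=\overline{G(\pa_t^jr^N)}-\overline{G_j},\qquad\overline{\ell_{pp}}\ge\nu .
\]
By induction on $j$ we obtain
\begin{equation}\label{eq:lip}
\|\pa_t^j\eta\|_{1,\eps}\le C(R,M_*)\qquad(1\le j\le k-1).
\end{equation}
In particular $\|\eta(t)-\eta_0^N\|_{1,\eps}\le tC(R,M_*)$.

\emph{Step 2: the top derivative.} Since $\pa_t^kr^N=0$, Lemma \ref{lem:top} shows that $h=\pa_t^k\eta$ satisfies $L_\eta h=f_1+f_2$ on $V_N$. We may test with $h_t\in V_N$.

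For $1\le j\le k-1$ we have $\|\pa_t^j\eta\|_V\le CR+tM_*\le CR+1$. Hence $K_0$ depends only on $R$. By \eqref{eq:boot}, \eqref{eq:lip} and Lemma \ref{lem:top},
\[
K_1\le C(R,M_*),\qquad\|f\|_t\le C(R)+tC(R,M_*).
\]
Lemma \ref{lem:energy} now gives
\[
M(t)\le C_1(R)\,e^{tC(R,M_*)}\big(1+tC(R,M_*)\big).
\]
Choose $M_*\ge4C_1(R)$, and then $T$ small. For $t\le3T$, both inequalities in \eqref{eq:boot} then hold with half the constants. The proposition follows by continuity.
\end{proof}

\subsection{Passing to the limit and back to the Euler equation}
A sequence bounded in $\|\cdot\|_{\al,1/N}$, with $N\to\infty$, has a uniformly convergent subsequence whose limit is in $C^\al$. This is the usual Arzel\`a--Ascoli argument.

For $j<k$, the functions $\pa_t^j\eta^N$ are uniformly Lipschitz in time with values in $H^1$, and $\pa_t^k\eta^N$ is uniformly Lipschitz with values in $H$. Along a subsequence we therefore have, for every $t\in[0,3T]$,
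\[
\pa_t^j\eta^N(t)\to\pa_t^j\eta(t)\ \text{ in }\Lip\quad(j<k),\qquad
\pa_t^k\eta^N(t)\rightharpoonup\pa_t^k\eta(t)\ \text{ in }V .
\]
For $j<k$ the limits are bounded in $C^{1,\al}$. By interpolation,
\[
\eta\in C^{k-1}([0,3T];C^1)\cap C^k([0,3T];C^0),
\]
and so $\eta\in\cC_{3T}$.

Let $\xi$ be a weak limit point in $H$ of $\pa_t^{k+1}\eta^N(t)$. By Remark \ref{rem:weak} and the density of $\bigcup_NV_N$ in $V$,
\[
E_{k-1}(\eta(t),\dots,\pa_t^k\eta(t),\xi)=0.
\]
This equation determines $\xi$. Hence $\pa_t^{k+1}\eta^N(t)$ converges weakly for every $t$, and its limit is $\pa_t^{k+1}\eta(t)$. For the same reason this limit is weakly continuous in $t$.

In the same way, $E_0=\dots=E_{k-1}=0$ along $\eta$ at every time. In particular $\cE(\eta)=0$. By Proposition \ref{prop:equiv}, we have constructed a classical solution of (WW).

It remains to show that $\eta\in X^k_T$. Let $h=\pa_t^k\eta$. At each time the forms $m,c,a$ of $\eta^N$ converge in norm to those of $\eta$. By Remark \ref{rem:weak} and dominated convergence, $L_\eta h=f_1+f_2$ in the sense of distributions. Here $f_1$ is bounded in $H^*$ and $f_2$ is Lipschitz in $V^*$.

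By \eqref{eq:identity} and Proposition \ref{prop:uniform}, the energies of the approximations satisfy $e^N(t)\le e^N(0)+Ct$. The initial values converge strongly, so weak lower semicontinuity gives
\[
e(t)\le e(0)+Ct .
\]
As $t\downarrow0$, the pair $(h,h_t)(t)$ tends weakly to $(\eta_k,\eta_{k+1})$. The quadratic part of $e$ is the square of a Hilbert norm on $V\times H$ which depends continuously on $t$. The last inequality therefore forces strong convergence. Proposition \ref{prop:weak} gives $h\in C([0,2T];V)\cap C^1([0,2T];H)$.

Finally, Lemma \ref{lem:lower} with $\eps=0$ gives
\begin{equation}\label{eq:recover}
\ell_p(x,\eta,\eta_x)=-G_0,\qquad\pa_x\pa_t^j\eta=-G_j/\ell_{pp}\quad(1\le j\le k-1).
\end{equation}
The first equation can be solved for $\eta_x$, since $\ell_{pp}\ge\nu$. These formulas show successively that $\eta,\dots,\pa_t^{k-1}\eta$ are continuous with values in $C^{1,\al}$. Thus $\eta\in X^k_{2T}$, with a bound depending only on $R$. This proves Theorem \ref{thm:main}(1).

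\subsection{Uniqueness and continuous dependence}
Let $\eta,\tilde\eta\in\cC_{T'}$ solve $\cE=0$ with the same data, and let $u=\eta-\tilde\eta$. Since $\cO$ is convex,
\[
0=\cE(\eta)-\cE(\tilde\eta)=\int_0^1L_{\tilde\eta+\theta u}\,u\;d\theta .
\]
The averaged operator has the form \eqref{eq:L} and satisfies the assumptions of Section \ref{sec:linear}. Also $u\in C^1([0,T'];V)\cap C^2([0,T'];H)$. Lemma \ref{lem:energy} gives $u=0$.

Our solution satisfies $\|\eta\|_{\Lip}\le r_0/2$. Suppose that another classical solution agrees with it at some time. For a short time afterwards, its surface is a $C^2$ graph with values in $\cO$. By Proposition \ref{prop:equiv} and the previous paragraph, the two solutions agree during that time. A continuity argument proves Theorem \ref{thm:main}(2).

Now let $J^n\to J$ in $\cJ^k$, with all data as in Theorem \ref{thm:main}. The solutions $\eta^n$ are bounded in $X^k_{2T}$. By compactness and the uniqueness just proved,
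\[
\eta^n\to\eta\quad\text{in }C^{k-1}([0,2T];C^1)\cap C^k([0,2T];C^0).
\]
So the forms $m,c,a$ of $\eta^n$ converge to those of $\eta$ in $C^1([0,2T])$. Let $h^n=\pa_t^k\eta^n$, and let $f^n$ be the corresponding source. By Lemma \ref{lem:top},
\[
\|f^n-f\|_t\le o(1)+C\int_0^tN_{h^n-h}\qquad(n\to\infty).
\]
We compare $h^n$ with $S_\tau h$:
\[
L_{\eta^n}(h^n-S_\tau h)=(f^n-f)+(f-L_\eta S_\tau h)+(L_\eta-L_{\eta^n})S_\tau h .
\]
For fixed $\tau$, the function $S_\tau h$ is smooth in time with values in $V$. Hence the last term tends to $0$ in $\|\cdot\|_T$ as $n\to\infty$. Proposition \ref{prop:weak} and Gronwall's inequality give
\[
\limsup_{n\to\infty}\sup_{[0,T]}N_{h^n-h}\le C\Big(\sup_{[0,T]}N_{S_\tau h-h}+\|f-L_\eta S_\tau h\|_T\Big).
\]
The right side tends to $0$ with $\tau$, again by Proposition \ref{prop:weak}. By \eqref{eq:recover}, the lower derivatives then converge in $C([0,T];C^{1,\al})$. This completes the proof of Theorem \ref{thm:main}.\qed

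\subsection{Construction of admissible data}
We use Graves' theorem \cite{Gr}: if a $C^1$ map between Banach spaces has a surjective differential at a point, it maps every neighborhood of that point onto a neighborhood of the image point. In this subsection, \emph{every variation $\delta_1$ of $\eta_1$ is required to vanish at $x=0$ and $x=1$}.

\begin{lemma}\label{lem:onto}
Let $n\ge1$ and $J\in\cJ^n$, with $\eta_0\in\cO$. For any $F_0,\dots,F_{n-1}\in V^*$ there is $\delta=(\delta_0,\dots,\delta_{n+1})\in V^n\times W^2$ such that $DE_j(J)\delta=F_j$ for all $j<n$. If $F_0,\dots,F_l\in Y$, then $\delta_0,\dots,\delta_l\in W$.
\end{lemma}

\begin{proof}
We claim that
\[
G\big(DE_j(J)\delta\big)=\ell_{pp}\pa_x\delta_j+\sum_{i<j}B_{ji}\delta_i+\sum_{i=j}^{j+2}C_{ji}\delta_i ,
\]
where $B_{ji}$ is bounded from $W$ to $C^\al$ and from $V$ to $L^2$, and $C_{ji}$ is bounded from $V$ to $C^\al$.

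Lemma \ref{lem:lower} gives all of this, except for $C_{00}$ and the second bound on $B_{ji}$. Up to local terms from $U''$, the operator $C_{00}$ consists of
\[
m'[\delta_0;\eta_2,\zeta],\qquad m''[\delta_0,\eta_1;\eta_1,\zeta],\qquad m''[\zeta,\delta_0;\eta_1,\eta_1].
\]
In \eqref{eq:crit} these have costs $6/7$, $5/7$ and $1$. For $B_{ji}$, take $\delta_i,\zeta\in V$. A term (I) or (II) then has either at most two non-Lipschitz shape arguments and both fluxes in $V$, or one such shape argument and one flux in $H$. The cost is at most $6/7$. A term (III) has only $\delta_i$ and $\zeta$ outside $\Lip$. This proves the claim, and the last assertion of the lemma follows by induction on $j$.

As a map from $(\delta_0,\dots,\delta_{n-1})\in V^n$ to $(L^2)^n$, the system is a triangular isomorphism plus a compact operator. So its range on the space of allowed variations has finite codimension and is closed.

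Let $(\zeta_0,\dots,\zeta_{n-1})\in V^n$ annihilate this range. Varying $\delta_{n+1}$ alone gives $m[\delta_{n+1},\zeta_{n-1}]=0$ for all $\delta_{n+1}\in W$, so $\zeta_{n-1}=0$. Varying $\delta_n,\dots,\delta_2$ in turn gives $\zeta_{n-2}=\dots=\zeta_0=0$. Hence the map is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:data}]
\emph{Step 1: order one.} Let $J=(0,\bar\eta_1,0)\in\cJ^1$. By \eqref{eq:U}, \eqref{eq:hadamard} and the hypothesis on $\bar\eta_1$,
\[
E_0(J)[\zeta]=m'[\bar\eta_1;\bar\eta_1,\zeta]+\int_Iu\zeta\,dx
\]
with $u$ continuous. The first term is in $H^*$. Approximating $u$ by smooth functions, we find $F\in H^*$ arbitrarily close to $E_0(J)$ in $Y$.

By Lemma \ref{lem:onto} and Graves' theorem, there is a small $\delta\in W^3$ with $E_0(J+\delta)=F$. Subtract from the last entry of $J+\delta$ the element $\xi\in H$ with $m(\delta_0)[\xi,\cdot]=F$. We obtain an element of $\cA_1$ whose first two entries are close to $(0,\bar\eta_1)$.

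\emph{Step 2: smoothing the last two entries.} Let $J\in\cA_n$. Choose a small variation $p$ of the last two entries, in $V\times H$, so that the last two entries of $J+p$ lie in $W$. The map
\[
(\delta,p)\mapsto\big((E_j(J+p+\delta))_{j<n},\,p\big),\qquad\delta\in W^{n+2},
\]
takes values in $Y^n\times V\times H$. By Lemma \ref{lem:onto}, its differential at $0$ is onto the product of $Y^n$ and the space of allowed $p$. So there is a small $\delta$ with $J'=J+p+\delta\in\cA_n$. All entries of $J'$ are in $C^{1,\al}$.

\emph{Step 3: raising the order.} We have $(J',0)\in\cJ^{n+1}$. By Lemmas \ref{lem:lower} and \ref{lem:onto}, the map
\[
\delta\mapsto\big(E_j((J',0)+\delta)\big)_{j\le n},\qquad W^n\times V\times W^2\to Y^n\times V^*,
\]
is $C^1$, with surjective differential at $0$. Since $H^*$ is dense in $V^*$, there is a small $\delta$ for which
\[
E_0=\dots=E_{n-1}=0,\qquad E_n\in H^*.
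\]
As in Step 1, changing the last entry by an element of $H$ makes $E_n=0$, and it does not affect the other equations. Lemma \ref{lem:lower} then shows that $\eta_n\in W$. We have obtained an element of $\cA_{n+1}$.

Repeating Steps 2 and 3, we reach $\cA_k$ with an arbitrarily small change of $(\eta_0,\eta_1)$ in $C^{1,\al}\times V$. All variations have mean zero, so the area is unchanged. The end values of $\eta_1$ are unchanged too. By Theorem \ref{thm:main} the new data satisfy the contact law, so their angles are $\om_{l*}$ and $\om_{r*}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, Cauchy theory for the gravity water waves system with non localized initial data, arXiv:1305.0457.

\bibitem{BG} K. Beyer and M. G\"unther, On the Cauchy problem for a capillary drop. I. Irrotational motion, {\it Math. Methods Appl. Sci.} {\bf 21} (1998), 1149--1183.

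\bibitem{CF} R. Coifman and C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, {\it Studia Math.} {\bf 51} (1974), 241--250.

\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, {\it J. Amer. Math. Soc.} {\bf 20} (2007), 829--930.

\bibitem{DH} C. Dafermos and W. Hrusa, Energy methods for quasilinear hyperbolic initial-boundary value problems. Applications to elastodynamics, {\it Arch. Ration. Mech. Anal.} {\bf 87} (1985), 267--292.

\bibitem{F} K. O. Friedrichs, The identity of weak and strong extensions of differential operators, {\it Trans. Amer. Math. Soc.} {\bf 55} (1944), 132--151.

\bibitem{GiT} D. Gilbarg and N. Trudinger, {\it Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} L. M. Graves, Some mapping theorems, {\it Duke Math. J.} {\bf 17} (1950), 111--114.

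\bibitem{GT} Y. Guo and I. Tice, Stability of contact lines in fluids: 2D Navier--Stokes flow, arXiv:2010.15713.

\bibitem{GTWYZ} Y. Guo, I. Tice, L. Wu, X. Yang and Y. Zheng, Global well-posedness of contact lines: 2D Navier--Stokes flow, arXiv:2407.17895.

\bibitem{HLW} J. Huang, S. Li and C. Wang, Local well-posedness for compressible capillary-gravity water waves with acute contact angles, arXiv:2608.16007.

\bibitem{KW} R. Kinsey and S. Wu, A priori estimates for two-dimensional water waves with angled crests, arXiv:1406.7573.

\bibitem{L} D. Lannes, Well-posedness of the water-waves equations, {\it J. Amer. Math. Soc.} {\bf 18} (2005), 605--654.

\bibitem{Mi} J. W. Miles, On Hamilton's principle for surface waves, {\it J. Fluid Mech.} {\bf 83} (1977), 153--158.

\bibitem{M} M. Ming, A priori energy estimate with decay in weighted norms for the water-waves problem with contact points, arXiv:2401.00377.

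\bibitem{MW1} M. Ming and C. Wang, Water waves problem with surface tension in a corner domain I: a priori estimates with constrained contact angle, {\it SIAM J. Math. Anal.} {\bf 52} (2020); arXiv:1709.00180.

\bibitem{MW2} M. Ming and C. Wang, Water waves problem with surface tension in a corner domain II: the local well-posedness, {\it Comm. Pure Appl. Math.} {\bf 74} (2021); arXiv:1812.09911.

\bibitem{MW3} M. Ming and C. Wang, Local well-posedness of the capillary-gravity water waves with acute contact angles, {\it Arch. Ration. Mech. Anal.} {\bf 248} (2024); arXiv:2112.14001.

\bibitem{Po} Ch. Pommerenke, {\it Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{dP} T. de Poyferr\'e, A priori estimates for water waves with emerging bottom, arXiv:1612.04103.

\bibitem{RE} W. Ren and W. E, Boundary conditions for the moving contact line problem, {\it Phys. Fluids} {\bf 19} (2007), 022101.

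\bibitem{Sch} B. Schweizer, On the three-dimensional Euler equations with a free boundary subject to surface tension, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 22} (2005), 753--781.

\bibitem{SZ} J. Shatah and C. Zeng, Local well-posedness for fluid interface problems, {\it Arch. Ration. Mech. Anal.} {\bf 199} (2011), 653--705.

\bibitem{Wu} S. Wu, Well-posedness in Sobolev spaces of the full water wave problem in 2-D, {\it Invent. Math.} {\bf 130} (1997), 39--72.

\end{thebibliography}
\end{document}
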